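\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\su}{\mathfrak{su}}
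\newcommand{\hU}{\widehat{U}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Real $K$-theory and the Taylor tower of $BO(-)$]{The Taylor tower of $BO(-)$ and a Whitehead theorem for real $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the $C_2$-action given by complex conjugation to study the Taylor tower of the functor $BO(-)$ at the prime $2$. The dual of the $2^k$-th derivative turns out to be an extension of two retracts of wedges of equivariant cells, of dimensions $k-1$ and $k$. It follows that the spectral sequence of the reduced tower at $V=\R$ collapses at the third page, and that only two layers survive. For every non-zero $V$, the Taylor filtration of $\pi_*(O/O(V))$ differs from the stable Bousfield--Kan filtration by at most one. We also prove a Whitehead theorem for $ko$: a class in rank at most $n$ which dies in $ko$ already dies in rank $4n$, and the rank filtration refines to an explicit resolution by summands of classifying spaces. This comes from a general exactness theorem for graded $E_\infty$-monoids built from classifying spaces of compact Lie groups.
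\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

A power series is informative only as far as one understands the cancellation among its terms. The same holds for the towers of functor calculus. To a functor $F$ from Euclidean spaces to pointed spaces, the orthogonal calculus of Weiss \cite{Wei95} attaches a tower
\[
\begin{tikzcd}[row sep=small]
 & \vdots \arrow[d] & \\
 & T_2F(V) \arrow[d] & \Omega^\infty (S^{2V}\wedge\Theta^2F)_{hO(2)} \arrow[l] \\
 & T_1F(V) \arrow[d] & \Omega^\infty (S^{V}\wedge\Theta^1F)_{hO(1)} \arrow[l] \\
F(V) \arrow[r] \arrow[ur] \arrow[uur] & T_0F(V) &
\end{tikzcd}
\]
where the derivative $\Theta^nF$ is a spectrum with an action of $O(n)$. The layers are stable objects. The unstable information in $F(V)$ is carried by the differentials in the spectral sequence of the tower.

The basic example is $BO(-)\colon V\mapsto BO(V)$. Weiss found its first three derivatives, and Arone \cite{Aro02} found all of them. This paper is about its differentials.

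There is a model for what a complete answer can look like. G.~W.~Whitehead conjectured that, at a prime $p$, a homotopy class of the symmetric power $Sp^n(\Sph)$ which dies in $H\Z$ already dies in $Sp^{pn}(\Sph)$. This was proved by Kuhn \cite{Kuh82} and by Kuhn and Priddy \cite{KP85}. Behrens \cite{Beh11} and Kuhn \cite{Kuh15} proved the companion statement that the spectral sequence of the Goodwillie tower of $S^1$ collapses at the second page. Arone and Lesh \cite{AL07,AL10} generalised the symmetric power filtration to $K$-theory spectra, and conjectured analogues of both statements for $ku$ and $BU(-)$. Arone, Dwyer and Lesh \cite{ADL16,ADL19} proposed to attack such statements through the Bredon homology of partition and decomposition complexes and the Bousfield--Kan resolution. For that programme, Bergner, Joachimi, Lesh, Stojanoska and Wickelgren \cite{BJLSW} studied fixed points in the complex case.

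The direct translation of these statements to the real case is false. The fibre of $BO(1)\to BO$ is $SO$, and $\pi_3SO$ is infinite, while the first layer $Q\R P^\infty$ has finite homotopy groups. Likewise $\pi_4ko$ does not come from the first stage $\Sigma^\infty BO(1)_+$ of the rank filtration. Becker \cite{Bec74} showed that $BO$ splits off $QBO(2)$, and Nagata, Nishida and Toda \cite{NNT82} proved a $C_2$-equivariant splitting of this kind for $KR$. We know of no earlier statement for the higher stages.

Versions of calculus with a $C_2$-action have been built by Taggart \cite{Tag22} and Yavuz \cite{Yav24}, and Bhattacharya and Hu \cite{BH24} treat finite groups. Yavuz's thesis ends with the functor $BO(-)$, and it is our starting point. We put a $C_2$-action on the derivatives of $BO(-)$ and use it to answer a non-equivariant question. The equivariant calculi themselves are not needed in the proofs.

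\subsection{The tower of $BO(-)$ and real $K$-theory}

Let $F(V)=O(V\oplus\R^\infty)/O(V)$ be the fibre of $BO(V)\to BO$. Its tower is the fibre of the map from the tower of $BO(-)$ to the constant term $BO$. At the prime $2$, its $n$-th layer is trivial unless $n=2^k$, and we index the spectral sequence by $k$.

\begin{main}[Theorem \ref{thm:collapse}]\label{A}
Localise at $2$, and let $i\geq2$ and $n\geq1$. The map $\pi_iF(\R)\to\pi_iT_2F(\R)$ is injective, and the groups $\pi_iT_{4n}F(\R)$ and $\pi_iF(\R)$ have the same image in $\pi_iT_nF(\R)$.

Hence, in total degrees at least $2$, the spectral sequence of the tower at $V=\R$ has $E_3=E_\infty$, and this page is concentrated in the first two layers.
\end{main}

For a general $V$ we identify what the tower measures. Let $Q=\Omega^\infty\Sigma^\infty$, and let $Q^\bullet F$ be the Bousfield--Kan resolution $[s]\mapsto Q^{s+1}F$.

\begin{main}[Theorem \ref{thm:filtrations}]\label{B}
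Let $V\neq0$, $i\geq2$ and $x\in\pi_iF(V)_{(2)}$. Let $a(x)$ be the least $s$ such that $x$ is non-zero in $\Tot_sQ^\bullet F(V)$, and let $w(x)$ be the least $k$ such that $x$ is non-zero in $T_{2^k}F(V)$. Then
\[ a(x)\leq w(x)\leq a(x)+1. \]
\end{main}

Three spaces appear in the remaining statements. Let $X_n$ and $W_n$ be the unreduced suspensions of the posets of proper orthogonal decompositions of $\R^n$ and $\C^n$. The group $\hU(n)=U(n)\rtimes C_2$ acts on $W_n$. Let $Y_n$ be the $O(n)$-space of points of $W_n$ fixed by complex conjugation. Write $R_nko$ for the rank filtration of $ko$, called the modified stable rank filtration in \cite{AL10}.

\begin{main}[Theorem \ref{thm:ko} and Corollary \ref{cor:ko}]\label{C}
After $2$-completion, the spectra
\[ P_k=\Sigma^{-k}\Sigma^\infty\Big((Y_{2^k})_{hO(2^k)}\vee(W_{2^k})_{h\hU(2^k)}\Big) \]
are retracts of finite wedges of classifying spaces of compact Lie groups. They form a complex over $ko$, and for every finite pointed complex $Z$ the sequence
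\[ \dots\to[Z,P_2]\to[Z,P_1]\to[Z,P_0]\to[Z,ko^\wedge_2]\to0 \]
is exact. For $n\geq1$, a class in $\pi_*(R_nko)_{(2)}$ which dies in $ko$ already dies in $R_{4n}ko$.
\end{main}

Exactness at $ko$ is Becker's theorem, as $P_0=BO(1)_+\vee BO(2)_+$. The rest follows from a general result, valid at all primes.

\begin{main}[Theorem \ref{thm:general}]\label{D}
Let $M=\coprod_{n\geq0}M_n$ be a graded $E_\infty$-monoid with $M_0\simeq*$. Suppose that each $M_n$ is a finite disjoint union of classifying spaces of compact Lie groups. Let $J_0\to J_1\to\cdots$ interleave with the $p$-completed rank filtration of the spectrum $\kk M$. Suppose that each $P_k=\Sigma^{-k}(J_k/J_{k-1})$ is a retract of a finite wedge of $p$-completed spectra $\Sigma^\infty BK_+$, with $K$ compact Lie. Then $[Z,P_\bullet]$ is a resolution of $[Z,\kk M]\otimes\Z_p$ for every finite pointed complex $Z$.
\end{main}

No information about the differentials of $P_\bullet$ is required.

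Theorems \ref{A}, \ref{B} and \ref{C} all rest on one cofibre sequence of spectra with an action of $O(2m)$,
\[ O(2m)_+\wedge_{\hU(m)}W_m\longrightarrow X_{2m}\longrightarrow Y_{2m}. \]
We show in Theorem \ref{thm:weights} that, for $2m=2^k$, the outer terms are $2$-adically retracts of wedges of equivariant cells of dimensions $k-1$ and $k$ respectively. Each derivative of $BO(-)$ therefore occupies two consecutive degrees of a resolution. This accounts for the third page in Theorem \ref{A} and the factor $4$ in Theorem \ref{C}.

\subsection{Future work}

The example of $\pi_3SO$ shows that two layers are needed in Theorem \ref{A}. We have not decided whether the differential $d_2$ is actually non-zero, nor whether the last sentence of Theorem \ref{C} fails with $2n$ in place of $4n$. We do not claim that $P_\bullet$ is minimal.

The two summands of $P_k$ resemble the summands in a tom Dieck splitting. One would like to lift Theorems \ref{A} and \ref{C} to statements about genuine $C_2$-spectra, in a calculus of the kind built in \cite{Yav24}. We do not attempt this here.

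\section{Preliminaries}

This section collects the results that we quote. We work in $\infty$-categories, and we often write a pointed space for its suspension spectrum. A spectrum is \emph{$c$-connective} if its homotopy groups vanish below degree $c$. Subgroups are closed, and gothic letters denote Lie algebras. The prime $p$ is arbitrary in Sections \ref{sec:weights} and \ref{sec:general}. Elsewhere $p=2$.

\subsection{Group actions}

Let $G$ be a compact Lie group. We use genuine $G$-spectra, geometric fixed points $\Phi^H$ and Spanier--Whitehead duals $D(-)$ as in \cite{LMS86}, and we need three standard facts.

\begin{enumerate}
\item[(G1)] There is a Wirthm\"uller equivalence $G_+\wedge_KA\simeq\Map_K(G_+,S^{\fg/\fk}\wedge A)$.
\item[(G2)] If $H$ is finite and $\Phi^{H'}A\simeq0$ for all proper subgroups $H'$ of $H$, then $\Map_H(Z,A)\simeq\Map(Z^H,\Phi^HA)$ for every pointed $H$-complex $Z$.
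\item[(G3)] The space $(G/K)^H$ is a closed manifold. Its components are orbits of the identity component of the centraliser of $H$. In particular, they have dimension at most $\dim\fg^H$.
\end{enumerate}

\begin{theorem}[Segal conjecture]\label{thm:segal}
Let $H$ be a finite $p$-group.
\begin{enumerate}
\item \cite{Car84} For a finite genuine $H$-spectrum $A$, the map $(A^H)^\wedge_p\to(A^\wedge_p)^{hH}$ is an equivalence.
\item \cite{MSZ89} The same holds for $A=\Sigma^\infty B_HK_+$, where $K$ is a compact Lie group and $B_HK$ is its $H$-equivariant classifying space.
\end{enumerate}
\end{theorem}

\subsection{Orthogonal calculus}

The functors $T_n$ and $\Theta^n$ preserve finite limits. The fibre of $T_nF(V)\to T_{n-1}F(V)$ is $\Omega^\infty(S^{nV}\wedge\Theta^nF)_{hO(n)}$, naturally in $F$ \cite{Wei95,BO13}. The space $T_nF(V)$ depends only on the values of $F$ on spaces containing $V$.

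\begin{lemma}[\cite{Wei98}]\label{lem:agree}
If, for some constant $b$, a map of functors is $((n+1)\dim V-b)$-connected at every $V$, then it induces an equivalence on $T_n$.
\end{lemma}

\begin{definition}
Let $E\neq0$ be an inner product space over $\R$, $\C$ or $\HH$. A \emph{decomposition} of $E$ is a set of non-zero, mutually orthogonal subspaces with sum $E$. These subspaces are its \emph{pieces}. Decompositions form a topological poset $\mathcal D(E)$, with finer decompositions smaller. Let $L(E)$ be the subposet of decompositions with at least two pieces, and put
\[ X(E)=|\mathcal D(E)|/|L(E)|. \]
We write $X_n=X(\R^n)$ and $W_n=X(\C^n)$.
\end{definition}

The space $X(E)$ is the unreduced suspension of $|L(E)|$, and it is $S^0$ when $E$ is a line. It is a finite equivariant CW complex, with one orbit of cells for each orbit of non-degenerate simplices. For a spectrum $A$ with an action of $O(n)$, put $\DD A=\Map(A,S^{\fo(n)})$. We have $\DD\DD A\simeq A$ when the underlying spectrum of $A$ is finite.

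\begin{theorem}[{\cite[Theorem 2]{Aro02}}]\label{thm:arone}
For $n\geq1$, we have $\Theta^nBO(-)\simeq\DD X_n$ as spectra with an action of $O(n)$.
\end{theorem}

\begin{theorem}[\cite{AM99}, see also \cite{Kuh15}]\label{thm:AM}
The spectrum which defines the $n$-th Goodwillie layer of the identity at $S^1$ is mod $2$ acyclic unless $n=2^k$. In that case its lowest mod $2$ homology is in degree $2^{k+1}-2k-1$.
\end{theorem}

The Goodwillie layers at $S^V$ are also the layers of the orthogonal functor $V\mapsto S^V$ \cite{BE16}. We use three further results.

\begin{enumerate}
\item[(S1)] For $F(V)=O(V\oplus\R^\infty)/O(V)$, there is an equivalence, natural in $V$,
\[ \Sigma^\infty F(V)\simeq\bigvee_{n\geq1}(S^{nV}\wedge S^{\fo(n)})_{hO(n)} \]
\cite{Mil85,Cra87}.
\item[(S2)] There is a natural map $\bigvee_{m\geq1}(Z^{\wedge m})_{h\Sigma_m}\to\Sigma^\infty QZ$, which is an equivalence for connected $Z$. This is the Snaith splitting; see \cite[Section 2]{Kuh15}.
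\item[(S3)] If $Z$ is $r$-connected and $r\geq1$, then $Z\to\Tot_sQ^\bullet Z$ is at least $(s+2)r$-connected \cite{BH22}.
\end{enumerate}

\subsection{Weights}

The following formalism is due to Bondarko \cite{Bon10}. Let $\cH$ be a class of objects in a stable $\infty$-category, closed under finite sums and retracts. Suppose that $\cH$ is \emph{negative}, meaning that $[C,\Sigma^iC']=0$ for $C,C'\in\cH$ and $i>0$.

\begin{definition}
An object has \emph{weights in $[a,b]$} if it can be built from the classes $\Sigma^j\cH$, $a\leq j\leq b$, by finitely many extensions and retracts. It is \emph{pure of weight $k$} if one can take $a=b=k$.
\end{definition}

Every map from an object with weights at most $k$ to one with weights at least $k+1$ is null. So an extension between two pure objects of weight $k$ splits, and these objects form the class $\Sigma^k\cH$.

\begin{lemma}\label{lem:complex}
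Let $A$ have weights in $[a,b]$. Suppose that $A$ has a finite filtration with $A_j/A_{j-1}\simeq\Sigma^jC_j$ and $C_j\in\cH$. Then every homological or cohomological functor takes the complex $C_\bullet$ to a complex which is exact outside the degrees $[a,b]$.
\end{lemma}

\begin{proof}
Let $j<a$. The map $A_j\to A$ is null, so $A_j\to A_{j+1}$ lifts to $\Sigma^{-1}(A/A_{j+1})$. This has weights at least $j+1$, so $A_j\to A_{j+1}$ is null. Hence the sequences $A_j\to\Sigma^jC_j\to\Sigma A_{j-1}$ split for $j\leq a$. Splicing them gives exactness below degree $a$.

Let $j\geq b$. The map $A\to A/A_j$ is null, so $A/A_{j-1}\to A/A_j$ extends over $\Sigma A_{j-1}$. This has weights at most $j$, so the map is null. Splicing the resulting split sequences gives exactness above degree $b$.
\end{proof}

\section{Equivariant weights}\label{sec:weights}

We now put weights on spectra with an action of a compact Lie group $G$, and show how to read them off from fixed points. In this section all spectra are $p$-completed, and $\mathcal C_G$ is the $\infty$-category of $p$-complete spectra with an action of $G$.

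\subsection{Cells}

\begin{definition}
Let $\cH_G\subset\mathcal C_G$ consist of the retracts of finite wedges of spectra $G/K_+$. Let $\cH$ consist of the retracts of finite wedges of spectra $BK_+$, where $K$ runs over all compact Lie groups.
\end{definition}

Let $T$ be a maximal torus of $G$. Let $\Pi\subset N_G(T)$ be the preimage of a Sylow $p$-subgroup of $N_G(T)/T$. The Euler characteristic of $G/\Pi$ is prime to $p$. By the transfer, the unit of $\mathcal C_G$ is therefore a retract of $G/\Pi_+$, and also of its dual. Following Feshbach \cite{Fes87}, we approximate $\Pi$ by finite groups.

\begin{lemma}\label{lem:approx}
There is an increasing sequence of finite $p$-subgroups $\Pi_i\subset\Pi$ such that the $\Pi$-space $\mathbf E=\hocolim_i\Pi/\Pi_i$ has mod $p$ acyclic fixed points $\mathbf E^H$ for every finite $p$-subgroup $H\subset\Pi$.
\end{lemma}

\begin{proof}
Let $\Pi/T$ have order $p^r$. The extension class in $H^2(\Pi/T;T)$ is killed by $p^r$, so it comes from the $p^r$-torsion subgroup $T[p^r]$. Thus there is a subgroup $\Pi_r$ which maps onto $\Pi/T$ and meets $T$ in $T[p^r]$. For $i\geq r$ put $\Pi_i=T[p^i]\Pi_r$.

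The space $\Pi/\Pi_i$ is a torsor under $T/T[p^i]\cong T$, on which $H$ acts by affine maps. The transition maps cover the $p$-th power map of $T$. The obstruction to a fixed point lies in $H^1(H;T)$ and is multiplied by $p$ at each step, so it eventually vanishes. From then on the fixed sets are torsors under $T^H$. The component group of $T^H$ is a finite $p$-group, so a high iterate of the $p$-th power map is zero on its reduced mod $p$ homology.
\end{proof}

Taking $H=1$ shows that $A^{h\Pi}\simeq\holim_iA^{h\Pi_i}$ for $A\in\mathcal C_\Pi$.

\begin{proposition}\label{prop:negative}
The classes $\cH_G$ and $\cH$ are negative.
\end{proposition}

\begin{proof}
We must show that $A^{hK}$ is connective, where $A$ is either $G/K'_+$, or $BK'_+$ with the trivial action. Choose the groups $\Pi_i$ as above, for $K$ in place of $G$. Then $A^{hK}$ is a retract of $\holim_iA^{h\Pi_i}$. By Theorem \ref{thm:segal} and the tom Dieck splitting, each $A^{h\Pi_i}$ is connective, and its homotopy groups are finitely generated over $\Z_p$. The $\lim^1$ terms therefore vanish.
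\end{proof}

From now on, weights refer to these classes. They are preserved by pullback along a surjection of groups, by induction from a subgroup, and by homotopy orbits, since these exact functors take cells to cells.

\subsection{A fixed point criterion}

\begin{lemma}\label{lem:hfp}
Let $A$ be a finite genuine $G$-spectrum. Suppose that, for every finite $p$-subgroup $H$, the spectrum $\Phi^HA/p$ is $(c-\dim\fg^H)$-connective, and is zero unless $H$ is elementary abelian. Then $A^{hG}$ is $c$-connective.
\end{lemma}

\begin{proof}
It is enough to treat $(A/p)^{hG}$. By the transfer and (G1), this is a retract of $B^{h\Pi}$, where $B=S^{\fg/\ft}\wedge A/p$. For a genuine $\Pi$-spectrum $B'$, put
\[ \Psi(B')=\Map_\Pi(\mathbf E_+,B')=\holim_i(B')^{\Pi_i}. \]
By Lemma \ref{lem:approx} and Theorem \ref{thm:segal}, $B^{h\Pi}\simeq\Psi(B)$. The exact functor $\Psi$ sees only the restrictions to finite $p$-subgroups, and it lowers their connectivity by at most one.

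Let $\mathcal E$ be the family of elementary abelian $p$-subgroups of $\Pi$. The map $B\wedge E\mathcal E_+\to B$ is an equivalence on every finite $p$-subgroup, so we may replace $B$ by $B\wedge E\mathcal E_+$. The family $\mathcal E$ has finitely many conjugacy classes \cite{Qui71}. Add these one at a time, in order of size. This gives a finite filtration of $B\wedge E\mathcal E_+$, with quotients
\[ (\Pi\times_NE(N/H))_+\wedge\widetilde E\mathcal F\wedge B. \]
Here $H\in\mathcal E$, the group $N$ is its normaliser, and $\mathcal F$ is a family which contains the proper subgroups of $H$ but not $H$.

Filter $E(N/H)$ by finite skeleta. The connectivity of the remainders tends to infinity, and this is still so after applying $\Psi$. The subquotients are finite wedges of spectra $\Sigma^j\Pi/H_+\wedge\widetilde E\mathcal F\wedge B$ with $j\geq0$. By (G1) and (G2),
\[ \Psi(\Pi/H_+\wedge\widetilde E\mathcal F\wedge B)\simeq\Map_H(\mathbf E_+,S^\ft\wedge\widetilde E\mathcal F\wedge B)\simeq\Map(\mathbf E^H_+,S^{\fg^H}\wedge\Phi^HA/p). \]
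As $\mathbf E^H$ is mod $p$ acyclic, this is $S^{\fg^H}\wedge\Phi^HA/p$, which is $c$-connective.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $X$ be a finite pointed $G$-CW complex, and let $a$ and $b$ be integers. Suppose that, for every finite $p$-subgroup $H$, the homology $\widetilde H_*(X^H;\F_p)$ is concentrated in the degrees $[a,\,b+\dim\fg^H]$, and is zero unless $H$ is elementary abelian. Then $X$ has weights in $[a,b]$ in $\mathcal C_G$. If $a>b$, then $X\simeq0$ in $\mathcal C_G$.
\end{theorem}

\begin{proof}
By (G3), Lemma \ref{lem:hfp} applies to $D(G/K_+)\wedge X$ with $c=a$. It applies to $DX\wedge G/K_+$ with $c=-b$. Hence, in $\mathcal C_G$,
\[ [\Sigma^jG/K_+,X]=0\quad(j<a),\qquad[X,\Sigma^jG/K_+]=0\quad(j>b). \]
It follows that the maps $X^{(a-1)}\to X$ and $X\to X/X^{(b)}$ are null, where $X^{(j)}$ is the $j$-skeleton. So $X^{(b)}\to X$ has a section. This map factors through $X^{(b)}/X^{(a-1)}$ if $a\leq b$, and it is null if $a>b$.
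\end{proof}

\section{Equivariant decomposition spaces}

The criterion does not apply to $X_n$ itself. For example, every large cyclic subgroup of $SO(2)$ has fixed set $S^0$ in $X_2$. The remedy is to complexify and to retain the action of conjugation. Throughout this section, homology is reduced and has coefficients in $\F_2$, and logarithms are to base $2$.

\subsection{Connectivity and dimension}

\begin{lemma}\label{lem:base}
Let $\F$ be $\R$, $\C$ or $\HH$.
\begin{enumerate}
\item For $m\geq2$, the spectrum $X(\F^m)$ is $m$-connective.
\item We have $\dim X(\C^m)<\dim U(m)$ and $\dim X(\HH^m)<\dim Sp(m)$.
\item The homology of $X_n$ vanishes above degree $\dim O(n)+\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the transfer of vanishing lines along a bar construction, as in \cite{GKRW}. Consider functors from the groupoid of inner product spaces over $\F$ to spectra, under Day convolution, with unit $\mathbf 1$. An augmented commutative algebra $A$ has indecomposables $I(A)=|\Sym^\bullet\bar A|$. Here $\bar A$ is the augmentation ideal and $\Sym$ is the free non-unital commutative algebra monad. Since $I$ preserves pushouts, $I(\mathbf 1\otimes_A\mathbf 1)\simeq\Sigma I(A)$.

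Let $A$ be constant with value $\Sph$. Then $(\Sym^s\bar A)(E)$ is the suspension spectrum of the space of chains of $s$ decompositions of $E$, and so $I(A)(E)\simeq X(E)$. The bar construction $(\mathbf 1\otimes_A\mathbf 1)(E)$ is built from ordered decompositions. By the spectral theorem it is the sphere $S^{\Herm(E)}$ of the space of self-adjoint operators.

Now $\dim\Herm(E)\geq\dim_\F E$, strictly so unless $E$ is a line. At $E=\F^m$, every term of the simplicial object defining $I(\mathbf 1\otimes_A\mathbf 1)$ is therefore $m$-connective, and the term of degree zero is $(m+1)$-connective. Hence $\Sigma X(E)$ is $(m+1)$-connective.

(2) The finest decomposition in a non-degenerate $s$-simplex has at least $s+1$ pieces. The stabiliser of the simplex contains the isometry groups of these pieces, so it has dimension greater than $s$.

(3) Consider the fibre sequence $S^V\to BO(V)\to BO(V\oplus\R)$ and the cofibre sequence $O(n)/O(n-1)_+\to S^0\to S^{\R^n}$. They identify the spectrum in Theorem \ref{thm:AM} with $(S^{\R^n}\wedge\DD X_n)_{hO(n-1)}$.

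Suppose that the lowest non-zero homology of $\DD X_n$ lies in degree $j$. A $2$-group acting on a non-zero $\F_2$-vector space has non-zero coinvariants. So the lowest homology of the homotopy orbits lies in degree $j+n$. Therefore $n=2^k$ and $j=2^k-2k-1\geq-k$. The highest homology of $X_n$ lies in degree $\dim O(n)-j$.
\end{proof}

\subsection{Fixed points}

Let $E$ be a complex inner product space. Let $G(E)$ be the group of linear and antilinear isometries of $E$, modulo scalars. It acts on $X(E)$, and its Lie algebra is $\su(E)$. For a subgroup $H$, put $d(H)=\dim\su(E)^H$.

The two operations on decompositions used below are taken from \cite{BJLSW}. They commute with the identity component of the centraliser of $H$, and so they are continuous by (G3).

Let $H\subset G(E)$ be finite, and let $z\in H$ be central of order $2$. We define three objects.
\begin{itemize}
\item $L_z\subset L(E)^H$ consists of the decompositions all of whose pieces are preserved by $z$.
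\item $\cS\subset L(E)^H$ consists of the decompositions $\{E_1,E_2\}$ with $zE_1=E_2$. It is a closed manifold. For such a decomposition $H=H_1\times\langle z\rangle$, where $H_1$ is the stabiliser of $E_1$.
\item $\Th$ is obtained from the bundle over $\cS$ with fibres $X(E_1)^{H_1}$ by collapsing the section of basepoints.
\end{itemize}

\begin{lemma}\label{lem:involution}
There is a cofibre sequence
\[ |L_z|^\diamond\longrightarrow X(E)^H\longrightarrow\Sigma\Th, \]
where $\diamond$ denotes unreduced suspension. It is equivariant for the centraliser of $H$.
\end{lemma}

\begin{proof}
The elements of $\cS$ are maximal in $L(E)^H$, and they form an open and closed subset. Let $L'$ be the complement. For $\lambda\in L'$, let $\lambda/z$ be obtained by adding each piece to its image under $z$. It has at least two pieces, since $\lambda\notin\cS$. The inequality $\lambda\leq\lambda/z$ gives a deformation retraction of $|L'|$ onto $|L_z|$.

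An $H$-invariant strict refinement of $\{E_1,E_2\}\in\cS$ is the same as an element of $L(E_1)^{H_1}$. The space $|L(E)^H|$ is obtained from $|L'|$ by attaching cones on these posets, fibrewise over $\cS$. Hence $|L(E)^H|/|L'|\cong\Th$. Now take unreduced suspensions.
\end{proof}

\begin{proposition}\label{prop:fixed}
Let $\dim E=n$, and let $H\subset G(E)$ be a finite $2$-group. The homology of $X(E)^H$ is concentrated in the degrees $[\log n,\ \log n+d(H)]$. It is zero unless $H$ is elementary abelian.
\end{proposition}

\begin{proof}
We use induction on $n$. Let $H_0\subset H$ be the subgroup of linear elements. It has index at most $2$.

\emph{Case 1: $H=1$.} This follows from Lemma \ref{lem:base}(1) and (2), as $d(H)=n^2-1$.

\emph{Case 2: $H_0=1$ and $H\neq1$.} The generator $z$ is represented by a real or quaternionic structure on $E$. Accordingly, $|L_z|^\diamond$ is $X_n$ or $X(\HH^{n/2})$, and $d(H)$ is $\dim O(n)$ or $\dim Sp(n/2)$.

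If $E=\HH$, then $z$ takes each complex line to its orthogonal complement. So $X(E)^H=X(\C^2)$ and $d(H)=3$, and Case 1 applies. In all other cases the homology of $|L_z|^\diamond$ lies in the required range by Lemma \ref{lem:base}, since $m\geq1+\log m$ for every positive integer $m$.

If $n$ is odd, then $\cS$ is empty. If $n=2m$, then the stabiliser of a point of $\cS$ has identity component $U(m)$, so $\dim\cS=d(H)-m^2$. The fibres $X(\C^m)$ have homology in the degrees $[\log m,\ m^2-1]$. By the Serre spectral sequence, $\Sigma\Th$ has homology in the degrees $[\log n,\ d(H)]$. Now apply Lemma \ref{lem:involution}.

\emph{Case 3: $H_0\neq1$.} Choose $z\in H_0$ of order $2$ and central in $H$. Lift it to a linear involution, and let $\mu$ be the decomposition into its two eigenspaces. Elements of $H$ commute with the lift up to sign, so $\mu\in L_z$. Every $\lambda\in L_z$ has a common refinement $\lambda\wedge\mu\in L_z$ with $\mu$. The inequalities $\lambda\geq\lambda\wedge\mu\leq\mu$ contract $|L_z|$. Hence $X(E)^H\simeq\Sigma\Th$.

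At a point $\{E_1,E_2\}$ of $\cS$, the Lie algebra of the stabiliser in the centraliser of $H$ is
\[ \big(\su(E)\cap(\mathfrak u(E_1)\oplus\mathfrak u(E_2))\big)^H\cong\su(E_1)^{H_1}. \]
By (G3), the component of $\cS$ through this point has dimension $d(H)-d(H_1)$. By induction, the fibre has homology in the degrees $[\log n-1,\ \log n-1+d(H_1)]$. The Serre spectral sequence gives the required range.

Finally, suppose that $H$ is not elementary abelian. Its Frattini subgroup is a non-trivial normal subgroup contained in $H_0$, so we may choose $z$ in it. Then $H$ has no splitting $H_1\times\langle z\rangle$. Thus $\cS$ is empty and $X(E)^H$ is contractible.
\end{proof}

For $p$-toral subgroups of $U(n)$, the last assertion is due to \cite{BJLSW}.

\subsection{The weights of the derivatives}

Let $c$ denote complex conjugation on $\C^n$, and put $Y_n=W_n^c$. We regard $\hU(m)=U(m)\rtimes\langle c\rangle$ as the subgroup of $O(2m)$ which preserves the standard complex structure up to sign.

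\begin{theorem}\label{thm:weights}
Complete at $2$.
\begin{enumerate}
\item The objects $W_n\in\mathcal C_{\hU(n)}$ and $Y_n\in\mathcal C_{O(n)}$ are pure of weight $k$ if $n=2^k$. They are zero otherwise.
\item If $n$ is odd, then $X_n\simeq Y_n$. If $n=2m$, then there is a cofibre sequence
\[ O(n)_+\wedge_{\hU(m)}W_m\longrightarrow X_n\longrightarrow Y_n. \]
\end{enumerate}
In particular, $X_n$ has weights in $[k-1,k]$ if $n=2^k$, and it is zero otherwise.
\end{theorem}

\begin{proof}
(1) Apply Theorem \ref{thm:criterion} with $a=\lceil\log n\rceil$ and $b=\lfloor\log n\rfloor$. For $W_n$, take $G=G(\C^n)$. The hypothesis is then Proposition \ref{prop:fixed}. For $Y_n$, take $G=O(n)/\{\pm1\}$. For $H\subset G$ we have $Y_n^H=W_n^{H\times\langle c\rangle}$ and $d(H\times\langle c\rangle)=\dim\fo(n)^H$, so Proposition \ref{prop:fixed} applies again. Now pull back to $\hU(n)$ and $O(n)$.

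(2) Apply Lemma \ref{lem:involution} with $z=c$ and $H=\langle c\rangle$. We have $L_z=L(\R^n)$. A point of $\cS$ is the eigenspace decomposition of an orthogonal complex structure on $\R^n$, which it determines up to sign. So $\cS$ is empty for odd $n$, and $\cS=O(n)/\hU(m)$ for $n=2m$. The invariant refinements of this point are the decompositions of $\R^n$ into complex subspaces. Hence $\Th=O(n)_+\wedge_{\hU(m)}W_m$.
\end{proof}

\begin{example}
For $n=2$, the poset $L(\R^2)$ is the circle $O(2)/D_8$. Conjugation fixes one further decomposition of $\C^2$, whose two lines it exchanges. The sequence is $S^0\to X_2\to\Sigma\,O(2)/D_{8+}$, with outer terms of weights $0$ and $1$.
\end{example}

\section{The Whitehead theorem}

We compare the rank filtration with the bar resolution. The bar resolution is exact for formal reasons, and weights carry this exactness over to any pure filtration.

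\subsection{Pure filtrations are exact}\label{sec:general}

Let $M=\coprod_{n\geq0}M_n$ be a graded $E_\infty$-monoid with $M_0\simeq*$, and let $\kk M$ be its group completion spectrum. Following \cite{AL10}, let $R_NM$ be the spectrum of the $\Gamma$-space of tuples in $M$ of total rank at most $N$. The colimit of the spectra $R_NM$ is $\kk M$.

Let $C$ be the monad on pointed spaces whose algebras are $E_\infty$-monoids, and give $M$ its unit as basepoint. Put $A_s=C^{s+1}M$ for $s\geq-1$. The \emph{bar resolution} of $\kk M$ is the simplicial spectrum
\[ B_s=\kk A_s\simeq\Sigma^\infty A_{s-1}. \]
Its realisation is $B_{-1}=\kk M$. The face $d_0\colon\Sigma^\infty A_s\to\kk A_s$ is the counit. The face $d_{i+1}$ is the suspension of $d_i\colon A_s\to A_{s-1}$.

\begin{lemma}\label{lem:bar}
For a finite pointed complex $Z$, the complex $[Z,B_\bullet]$ is a resolution of $[Z,\kk M]$.
\end{lemma}

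\begin{proof}
Let $s\geq-1$, and let $y\in[Z,B_s]$ have all its faces zero. We look for an element of $[Z,B_{s+1}]$ whose face $d_0$ is $y$ and whose other faces are zero.

Regard $y$ as a map from $Z$ to $A_s^{\mathrm{gp}}=\Omega^\infty B_s$. It gives a stable class $[y]-[0]\in[Z,\Sigma^\infty_+A_s^{\mathrm{gp}}]$. For $u\in\pi_0A_s$, the counit takes $u\cdot([y]-[0])=[u+y]-[u]$ to $y$.

By the group completion theorem \cite{MS76}, $\Sigma^\infty_+A_s^{\mathrm{gp}}$ is the localisation of $\Sigma^\infty_+A_s$ at $\pi_0A_s$. Since $Z$ is finite, some class $u\cdot([y]-[0])$ lifts to $v\in[Z,\Sigma^\infty_+A_s]$. For $0\leq i\leq s$ we have $d_iy=0$, so $d_iv$ vanishes in the localisation of $\Sigma^\infty_+A_{s-1}$. It is therefore killed by an element of $\pi_0A_{s-1}$. Each $d_i$ is surjective on $\pi_0$. After multiplying $u$ and $v$ by a further element of $\pi_0A_s$, we may thus assume that $d_iv=0$ for all $i$. The image of $v$ in $[Z,\Sigma^\infty A_s]=[Z,B_{s+1}]$ is the required element.
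\end{proof}

The functor $R_N$ preserves geometric realisations, because finite products do. On a free monoid it gives the suspension spectrum of the generators of rank at most $N$, because configurations of two or more points vanish on stabilisation. Thus $R_NM=|R_NA_\bullet|$, and $R_NA_s$ is the wedge summand of $B_s$ of rank at most $N$. A non-degenerate point of $C^sM$ has at least $s+1$ labels in $M$, and so has rank at least $s+1$. The skeletal filtration of $R_NM$ is therefore finite.

Now let $0=J_{-1}\to J_0\to J_1\to\cdots$ be any filtered spectrum, with colimit $J$. Put
\[ P_k=\Sigma^{-k}(J_k/J_{k-1}),\qquad E_k=\Sigma^{-k}(J/J_{k-1}). \]
The cofibre sequences $E_{k+1}\to P_k\to E_k$ splice to give a complex $P_\bullet\to J$.

\begin{lemma}\label{lem:ghost}
The following are equivalent.
\begin{enumerate}
\item For every finite pointed complex $Z$, the complex $[Z,P_\bullet]$ is a resolution of $[Z,J]$.
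\item For every such $Z$ and every $k\geq-1$, the map $[\Sigma^{k+1}Z,J/J_k]\to[\Sigma^{k+1}Z,J/J_{k+1}]$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (2) says that each map $[Z,P_k]\to[Z,E_k]$ is onto. If this holds for a given $k$ and all $Z$, then applying it to $\Sigma Z$ shows that
\[ 0\to[Z,E_{k+1}]\to[Z,P_k]\to[Z,E_k]\to0 \]
is exact. Splicing these sequences proves (1). Conversely, suppose that (1) holds and that the sequences are exact up to $k$. Then $[Z,E_{k+1}]$ is the group of cycles in $[Z,P_k]$, so $[Z,P_{k+1}]$ maps onto it.
\end{proof}

We say that two sequences of spectra \emph{interleave} if a subsequence of each is a subsequence of one common sequence.

\begin{theorem}\label{thm:general}
Suppose that each $M_n$ is a finite disjoint union of classifying spaces of compact Lie groups. Let $(J_k)$ interleave with $((R_NM)^\wedge_p)$, and suppose that $J_k/J_{k-1}$ is pure of weight $k$ for every $k\geq 0$. Then $[Z,P_\bullet]$ is a resolution of $[Z,\kk M]\otimes\Z_p$ for every finite pointed complex $Z$.
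\end{theorem}

\begin{proof}
Let $\mathcal T$ be the thick subcategory of $p$-complete spectra generated by $\cH$. We work in $\Ind(\mathcal T)$, so that the objects of $\cH$ become compact.

The part of $C^sM$ of a given positive rank is a finite disjoint union of classifying spaces of products of wreath products. So $(R_NA_s)^\wedge_p\in\cH$. Letting $N$ vary, we obtain a simplicial object of $\Ind(\mathcal T)$ whose terms are sums of objects of $\cH$. Write $\sk_k$ for its skeleta and $\mathbf J$ for its realisation. The skeletal filtration of each $R_NM$ is finite, so $\mathbf J$ is the ind-object $((R_NM)^\wedge_p)$. It is therefore also the ind-object $(J_k)$.

The objects $J_k$ and $\sk_k$ are built from $\Sigma^j\cH$, $j\leq k$, by sums, extensions and retracts. The objects $\mathbf J/J_k$ and $\mathbf J/\sk_k$ are filtered colimits of objects with weights at least $k+1$. By Proposition \ref{prop:negative} and compactness,
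\[ [J_k,\mathbf J/\sk_k]=0,\qquad[\sk_{k+1},\mathbf J/J_{k+1}]=0,\qquad[\Sigma J_k,\mathbf J/J_{k+1}]=0. \]
The first two equations provide the outer maps in a sequence of maps under $\mathbf J$,
\[ \mathbf J/J_k\longrightarrow\mathbf J/\sk_k\longrightarrow\mathbf J/\sk_{k+1}\longrightarrow\mathbf J/J_{k+1}. \]
The third equation shows that the composite is the canonical map.

Now take colimits in spectra. For a finite complex $Z$, the skeletal filtration gives the normalised complex of $[Z,B_\bullet]\otimes\Z_p$. By Lemmas \ref{lem:bar} and \ref{lem:ghost}, the middle map above is zero on $[\Sigma^{k+1}Z,-]$. Hence so is the composite, and Lemma \ref{lem:ghost} finishes the proof.
\end{proof}

\begin{remark}
For $M=\mathbb N$, the rank filtration is the symmetric power filtration of $H\Z$. At the prime $p$, its non-trivial subquotients are the spectra $\Sigma^kL(k)$, and $L(k)$ is a summand of $B(\Z/p)^k_+$ by Mitchell and Priddy \cite{MP83}. Theorem \ref{thm:general} therefore recovers Whitehead's conjecture from the Segal conjecture.
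\end{remark}

\subsection{The spectrum $ko$}

Take $M=\coprod_nBO(n)$, and write $R_n$ for the $2$-completion of $R_nko=R_nM$. In rank $n$, the space $C^sM$ is the homotopy orbit space of the space of chains of $s$ decompositions of $\R^n$. Modulo lower rank, the face $d_0$ is trivial unless the coarsest decomposition has a single piece. This gives the formula
\[ R_n/R_{n-1}\simeq(X_n)_{hO(n)} \]
of \cite{AL10}; see also \cite{HO20}. By Theorem \ref{thm:weights}, this quotient is zero unless $n$ is a power of $2$.

\begin{definition}
Let $J_k$ be the fibre of the composite
\[ R_{2^{k+1}}\longrightarrow(X_{2^{k+1}})_{hO(2^{k+1})}\longrightarrow(Y_{2^{k+1}})_{hO(2^{k+1})}. \]
\end{definition}

These spectra fit into a sequence $R_1\to J_0\to R_2\to J_1\to R_4\to\cdots$.

\begin{theorem}\label{thm:ko}
The spectrum $P_k=\Sigma^{-k}(J_k/J_{k-1})$ lies in $\cH$, and
\[ \Sigma^kP_k\simeq(Y_{2^k})_{hO(2^k)}\vee(W_{2^k})_{h\hU(2^k)}. \]
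For every finite pointed complex $Z$, the complex $[Z,P_\bullet]$ is a resolution of $[Z,ko^\wedge_2]$.
\end{theorem}

\begin{proof}
By construction, $R_{2^k}/J_{k-1}\simeq(Y_{2^k})_{hO(2^k)}$. This includes the case $k=0$, since $X_1=Y_1$. By Theorem \ref{thm:weights}(2), $J_k/R_{2^k}\simeq(W_{2^k})_{h\hU(2^k)}$. Both spectra are pure of weight $k$ by Theorem \ref{thm:weights}(1). Their extension $J_k/J_{k-1}$ therefore splits and is pure of weight $k$. Now apply Theorem \ref{thm:general}.
\end{proof}

\begin{corollary}\label{cor:ko}
For $n\geq1$, the maps from $\pi_*(R_nko)_{(2)}$ to $\pi_*(R_{4n}ko)_{(2)}$ and to $\pi_*ko_{(2)}$ have the same kernel.
\end{corollary}

\begin{proof}
All the groups are finitely generated, so we may complete at $2$. By Lemma \ref{lem:ghost}, the map $ko/J_k\to ko/J_{k+1}$ is zero on $\pi_i$ for $i\geq k+1$. Its source is $(k+1)$-connective, so it is zero on all homotopy groups. Thus a class in $\pi_*J_k$ which dies in $ko$ dies in $J_{k+1}$. If $2^k\leq n<2^{k+1}$, then $R_n\to R_{4n}$ factors as $R_n\simeq R_{2^k}\to J_k\to J_{k+1}\to R_{4n}$.
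\end{proof}

\section{The functor $BO(-)$}

We return to the functor $F(V)=O(V\oplus\R^\infty)/O(V)$. It has $T_0F\simeq*$, and its derivatives in positive degrees are those of $BO(-)$. We evaluate it only at $V\neq0$, where it is connected. As proposed in \cite{ADL16} for spheres, we compare its tower with the resolution $Q^\bullet F$.

\subsection{The tower of the resolution}

\begin{lemma}\label{lem:split}
For $s\geq0$ and $V\neq0$ there is an equivalence, natural in $V$,
\[ Q^{s+1}F(V)\simeq\Omega^\infty\bigvee_{n\geq1}(S^{nV}\wedge\Theta_n^s)_{hO(n)}, \]
where $\Theta_n^s$ is a finite wedge of spectra $\DD(O(n)/K_+)$. The functor $T_n$ projects onto the first $n$ summands, and $\Theta^n(Q^{s+1}F)\simeq\Theta_n^s$.
\end{lemma}

\begin{proof}
Consider wedges of functors $(S^{nV}\wedge S^\fk)_{hK}$, with $K\subset O(n)$ and $n\geq1$, having finitely many summands for each $n$. By (S1), $\Sigma^\infty F$ is such a wedge. The class is closed under the construction $\bigvee_m(-)^{\wedge m}_{h\Sigma_m}$, which replaces the groups $K$ by products of wreath products. By (S2) and induction, $\Sigma^\infty Q^sF$ lies in the class. By (G1), $O(n)_+\wedge_KS^\fk\simeq\DD(O(n)/K_+)$. This gives the equivalence.

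The $n$-th summand is $n$-homogeneous and $(n\dim V)$-connective. The remaining claims follow from Lemma \ref{lem:agree}.
\end{proof}

\begin{lemma}\label{lem:tot}
For $s\geq n-1$, the maps $T_nF\to\Tot_sT_nQ^\bullet F$ and $\Theta^nF\to\Tot_s\Theta^nQ^\bullet F$ are equivalences.
\end{lemma}

\begin{proof}
The space $F(V)$ is $(\dim V-1)$-connected. By (S3) and Lemma \ref{lem:agree}, the map $F\to\Tot_sQ^\bullet F$ is an equivalence on $T_n$ and on $T_{n-1}$. Both $T_n$ and $\Theta^n$ commute with the finite limit $\Tot_s$.
\end{proof}

Fix $V\neq0$ and $t\geq2$, and consider the cochain complexes
\[ \cK=\pi_t(Q^\bullet F(V))_{(2)},\qquad\cK_n=\pi_t(T_nQ^\bullet F(V))_{(2)}. \]
By Lemma \ref{lem:split}, the maps $\cK_n\to\cK_{n-1}$ are onto, and $\cK=\cK_N$ for $N\geq t$.

\begin{proposition}\label{prop:vanish}
Let $2^k\leq n<2^{k+1}$ and $N\geq n$. Then
\begin{enumerate}
\item $H^s(\cK_n)=0$ for $s>k$,
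\item $H^s(\ker(\cK_N\to\cK_n))=0$ for $s<k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of $\cK_m\to\cK_{m-1}$ is the localisation of $\pi_t(S^{mV}\wedge\Theta^mQ^\bullet F)_{hO(m)}$. It suffices to show that its cohomology lies in the degrees $j-1$ and $j$ if $m=2^j$, and vanishes otherwise. These groups are finitely generated, so we may complete at $2$.

By Lemma \ref{lem:split}, the simplicial object $\DD\Theta^mQ^\bullet F$ has its terms in $\cH_{O(m)}$. By Lemma \ref{lem:tot} and Theorem \ref{thm:arone}, its skeleta form a finite filtration of $\DD\Theta^mF\simeq X_m$. The $s$-th quotient is the $s$-fold suspension of the normalised term, which is a retract of the $s$-th term.

Theorem \ref{thm:weights} gives the weights of $X_m$. Apply Lemma \ref{lem:complex} to this filtration and to the cohomological functor which takes $A$ to $\pi_t$ of the $2$-completion of $(S^{mV}\wedge\DD A)_{hO(m)}$.
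\end{proof}

\subsection{The differentials}

Let $Z^\bullet$ be a pointed cosimplicial space whose $\Tot$ tower is eventually constant, and let $i\geq2$. A class in $\pi_i\Tot Z^\bullet$ has \emph{filtration at least $s$} if it vanishes in $\Tot_{s-1}$. The $s$-th filtration quotient is a subquotient of $H^s(\pi_{i+s}Z^\bullet)$, and for $s=0$ it is a subgroup \cite[Chapter X]{BK72}. By Lemma \ref{lem:tot}, this applies to $T_nF(V)=\Tot T_nQ^\bullet F(V)$. From now on all homotopy groups are localised at $2$. Proposition \ref{prop:vanish}(1) gives the following fact.
\begin{equation}\label{eq:top}
\text{If $n<2^{k+1}$, a class of filtration at least $k+1$ in $\pi_iT_nF(V)$ is zero.}
\end{equation}

\begin{theorem}\label{thm:filtrations}
Let $V\neq0$, $i\geq2$ and $x\in\pi_iF(V)$.
\begin{enumerate}
\item If $x$ vanishes in $\Tot_kQ^\bullet F(V)$, then it vanishes in $T_{2^k}F(V)$.
\item If $x$ vanishes in $T_{2^{k+1}}F(V)$, then it vanishes in $\Tot_kQ^\bullet F(V)$.
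\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from \eqref{eq:top}.

For (2), choose $N\geq2^{k+1}$ so large that $\Tot_kQ^\bullet F(V)\to\Tot_kT_NQ^\bullet F(V)$ is an isomorphism on $\pi_i$. This is possible by Lemma \ref{lem:split}. Let $Z^\bullet$ be the fibre of $T_NQ^\bullet F(V)\to T_{2^{k+1}}Q^\bullet F(V)$. The image of $x$ in $T_NF(V)$ lifts to $\pi_i\Tot Z^\bullet$. By Proposition \ref{prop:vanish}(2), $H^s(\pi_tZ^\bullet)=0$ for $s\leq k$ and $t\geq2$. So the lift vanishes in $\Tot_kZ^\bullet$, and $x$ vanishes in $\Tot_kQ^\bullet F(V)$.
\end{proof}

\begin{theorem}\label{thm:collapse}
Let $i\geq2$ and $n\geq1$.
\begin{enumerate}
\item The map $\pi_iF(\R)\to\pi_iT_2F(\R)$ is injective.
\item The groups $\pi_iT_{4n}F(\R)$ and $\pi_iF(\R)$ have the same image in $\pi_iT_nF(\R)$.
\item In total degrees at least $2$, the spectral sequence with $E_1^k=\pi_*(S^{\R^{2^k}}\wedge\Theta^{2^k}F)_{hO(2^k)}$ has $E_3=E_\infty$, and $E_3^k=0$ for $k\geq2$.
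\end{enumerate}
\end{theorem}

\begin{proof}
The space $F(\R)\simeq SO$ is an infinite loop space. Its structure map $QSO\to SO$ provides an extra codegeneracy for $Q^\bullet F(\R)$. So, for every $t\geq 2$, we have $H^0(\cK)=\pi_tF(\R)$ and $H^s(\cK)=0$ for $s>0$.

(1) Take $t=i$. By Proposition \ref{prop:vanish}(2), the map $H^0(\cK)\to H^0(\cK_2)$ is injective. It factors through $\pi_iT_2F(\R)$.

(2) Let $2^k\leq n<2^{k+1}$. By Proposition \ref{prop:vanish}(2), the kernel of $\cK\to\cK_{4n}$ has no cohomology below degree $k+2$. Hence $H^s(\cK)\cong H^s(\cK_{4n})$ for $s\leq k$.

Let $x\in\pi_iT_{4n}F(\R)$. Its image in $\Tot_0$ lies in $H^0(\cK_{4n})\cong\pi_iF(\R)$. So there is $y\in\pi_iF(\R)$ such that $x-y$ has filtration at least $1$. The groups $H^s(\cK_{4n})$ vanish for $1\leq s\leq k$, so $x-y$ has filtration at least $k+1$. By \eqref{eq:top}, $x$ and $y$ have the same image in $\pi_iT_nF(\R)$.

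(3) A class of $E_1^k$ survives to $E_3$ precisely when its image in $\pi_iT_{2^k}F(\R)$ lifts to $\pi_iT_{2^{k+2}}F(\R)$. By (2), this image then comes from some $y\in\pi_iF(\R)$, so the class is a permanent cycle. Thus $d_r=0$ for $r\geq3$. If $k\geq2$, then $y$ vanishes in $T_2F(\R)$, and so $y=0$ by (1). The class then has image zero in $\pi_iT_{2^k}F(\R)$, which means that it is a boundary.
\end{proof}

\begin{thebibliography}{BJLSW}

\bibitem[Aro02]{Aro02} G.~Arone, \emph{The Weiss derivatives of $BO(-)$ and $BU(-)$}, Topology 41 (2002), 451--481.

\bibitem[ADL16]{ADL16} G.~Arone, W.~Dwyer and K.~Lesh, \emph{Bredon homology of partition complexes}, Doc. Math. 21 (2016); arXiv:1306.0056.

\bibitem[ADL19]{ADL19} G.~Arone, W.~Dwyer and K.~Lesh, \emph{$p$-toral approximations compute Bredon homology}, arXiv:1901.07330.

\bibitem[AL07]{AL07} G.~Arone and K.~Lesh, \emph{Filtered spectra arising from permutative categories}, J. Reine Angew. Math. 604 (2007), 73--136.

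\bibitem[AL10]{AL10} G.~Arone and K.~Lesh, \emph{Augmented $\Gamma$-spaces, the stable rank filtration, and a $bu$ analogue of the Whitehead conjecture}, Fund. Math. 207 (2010), 29--70.

\bibitem[AM99]{AM99} G.~Arone and M.~Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. 135 (1999), 743--788.

\bibitem[BE16]{BE16} D.~Barnes and R.~Eldred, \emph{Comparing the orthogonal and homotopy functor calculi}, J. Pure Appl. Algebra 220 (2016); arXiv:1505.05458.

\bibitem[BO13]{BO13} D.~Barnes and P.~Oman, \emph{Model categories for orthogonal calculus}, Algebr. Geom. Topol. 13 (2013), 959--999.

\bibitem[Bec74]{Bec74} J.~C.~Becker, \emph{Characteristic classes and $K$-theory}, Lecture Notes in Math. 428, Springer, 1974.

\bibitem[Beh11]{Beh11} M.~Behrens, \emph{The Goodwillie tower for $S^1$ and Kuhn's theorem}, Algebr. Geom. Topol. 11 (2011); arXiv:1012.0810.

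\bibitem[BJLSW]{BJLSW} J.~Bergner, R.~Joachimi, K.~Lesh, V.~Stojanoska and K.~Wickelgren, \emph{Classification of problematic subgroups of $U(n)$}, Trans. Amer. Math. Soc. 371 (2019); arXiv:1407.0062.

\bibitem[BH24]{BH24} P.~Bhattacharya and Y.~Hu, \emph{Equivariant Weiss calculus}, arXiv:2410.12087.

\bibitem[BlH22]{BH22} J.~Blomquist and J.~Harper, \emph{Higher stabilization and higher Freudenthal suspension}, Trans. Amer. Math. Soc. 375 (2022); see also arXiv:1612.08623.

\bibitem[Bon10]{Bon10} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010), 387--504.

\bibitem[BK72]{BK72} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Car84]{Car84} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984), 189--224.

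\bibitem[Cra87]{Cra87} M.~C.~Crabb, \emph{On the stable splitting of $U(n)$ and $\Omega U(n)$}, Lecture Notes in Math. 1298, Springer, 1987.

\bibitem[Fes87]{Fes87} M.~Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology 26 (1987), 1--20.

\bibitem[GKRW]{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[HO20]{HO20} M.~Hausmann and D.~Ostermayr, \emph{Filtrations of global equivariant $K$-theory}, Math. Z. 295 (2020); arXiv:1510.04011.

\bibitem[Kuh82]{Kuh82} N.~J.~Kuhn, \emph{A Kahn--Priddy sequence and a conjecture of G.~W.~Whitehead}, Math. Proc. Cambridge Philos. Soc. 92 (1982), 467--483.

\bibitem[Kuh15]{Kuh15} N.~J.~Kuhn, \emph{The Whitehead conjecture, the tower of $S^1$ conjecture, and Hecke algebras of type A}, J. Topol. 8 (2015); arXiv:1308.4441.

\bibitem[KP85]{KP85} N.~J.~Kuhn and S.~B.~Priddy, \emph{The transfer and Whitehead's conjecture}, Math. Proc. Cambridge Philos. Soc. 98 (1985), 459--480.

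\bibitem[LMS86]{LMS86} L.~G.~Lewis, J.~P.~May and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[MSZ89]{MSZ89} J.~P.~May, V.~P.~Snaith and P.~Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. Oxford 40 (1989), 457--473.

\bibitem[MS76]{MS76} D.~McDuff and G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976), 279--284.

\bibitem[Mil85]{Mil85} H.~Miller, \emph{Stable splittings of Stiefel manifolds}, Topology 24 (1985), 411--419.

\bibitem[MP83]{MP83} S.~A.~Mitchell and S.~B.~Priddy, \emph{Stable splittings derived from the Steinberg module}, Topology 22 (1983), 285--298.

\bibitem[NNT82]{NNT82} M.~Nagata, G.~Nishida and H.~Toda, \emph{Segal--Becker theorem for $KR$-theory}, J. Math. Soc. Japan 34 (1982).

\bibitem[Qui71]{Qui71} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971), 549--572.

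\bibitem[Tag22]{Tag22} N.~Taggart, \emph{Unitary functor calculus with reality}, Glasg. Math. J. 64 (2022).

\bibitem[Wei95]{Wei95} M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995), 3743--3796.

\bibitem[Wei98]{Wei98} M.~Weiss, \emph{Erratum: Orthogonal calculus}, Trans. Amer. Math. Soc. 350 (1998), 851--855.

\bibitem[Yav24]{Yav24} E.~Yavuz, \emph{$C_2$-equivariant orthogonal calculus}, PhD thesis, arXiv:2408.15891.

\end{thebibliography}

\end{document}
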